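# An invariance principle for the Aldous and Ford diffusions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Markov chains on binary trees in which leaves are inserted at a constant rate away from the tips, while fringe subtrees of bounded size evolve at arbitrary rates. We assume neither reversibility, nor sampling consistency, nor knowledge of a stationary law. If such a chain is critical and its extinction time has a sufficiently heavy tail, then it converges to a self-similar Ford diffusion, whose index $\alpha$ is selected by the microscopic rates. Graph distances converge to $\alpha$-diversities, and spinal partitions converge to type-1 interval partition evolutions. The tail condition is open among critical chains. It holds for every reversible critical chain, and then $\alpha=1/2$. Thus the Aldous diffusion is the universal reversible limit for these chains, and it lies on a line of limits that is stable under non-reversible perturbation.

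## 1. Introduction

Trees in this paper are finite, rooted, binary, unordered and unlabelled. We write $\mathbb T$ for the set of trees, $\bullet$ for the tree with one leaf, and $|T|$ for the number of leaves of $T$. The *fringe subtree* $T_v$ consists of a vertex $v$ and its descendants. The tree whose root has subtrees $A$ and $B$ is $A\circ B$, and we set $A\circ\emptyset=A$.

**Definition 1.1.** Fix integers $1\le K<K'$. A tree is *small* if it has at most $K$ leaves, and *large* otherwise. The *twigs* of $T$ are its maximal small fringe subtrees. Its *core* is the set of $v$ for which $T_v$ is large.

A *rule* consists of a number $a>0$ and rates $q(U,U')\ge0$, for $U$ small and $U'\in\mathbb T\cup\{\emptyset\}$ with $|U'|\le K'$. It defines a Markov chain $(T(t),t\ge0)$ with two kinds of moves:

1. each twig $U$ is replaced by $U'$ at rate $q(U,U')$, its parent being contracted if $U'=\emptyset$;
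2. for each core vertex $v$, the subtree $T_v$ is replaced by $T_v\circ\bullet$ at rate $a$.

The chain is absorbed in $\emptyset$ at a time $\zeta\le\infty$. We always require that it can get from any tree to any other tree, and to $\emptyset$.

The same chain can be described with any larger $K$, by extending $q$ and increasing $K'$. For fixed $K$ and $K'$ we give the rules the Euclidean topology.

*Ford's rule* with parameter $\alpha\in(0,1)$ has $K=1$, $q(\bullet,\emptyset)=1$, $q(\bullet,\bullet\circ\bullet)=1-\alpha$ and $a=\alpha$. Its insertion weights are those of [6]. For $\alpha=\frac12$ it is the Poissonized form of Aldous's chain on cladograms [2].

Aldous conjectured that his chain has a diffusion limit on continuum trees. Löhr, Mytnik and Winter [12] proved this for sample shapes, and Nussbaumer and Winter [13] extended their theorem to Ford's chains. Forman, Pal, Rizzolo and Winkel [10] constructed the limit as a process of metric trees. Their branch lengths are the diversities of evolving interval partitions [8], and the metrics of [7] were designed to control these diversities.

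The authors of [10] expect their limit theorem to be one case of an invariance principle. The limit theorems known to us, however, rest on exact structure. This is either a commutation relation between up- and down-moves [5, 12, 13, 14, 15], or an autonomous birth-and-death evolution of block sizes [10, 16, 18]. Generic rules have neither, even when $K=2$ and we only change the rates at which a cherry gains or loses a leaf.

The first aim of this paper is to prove an invariance principle for general rules, including the convergence of branch lengths to diversities. The second is to find out which rules it covers and which limits occur.

The main idea is to measure a tree by its expected extinction time, which plays the part of a harmonic coordinate in homogenization. We show that at criticality this quantity is almost additive over subtrees. An exact product rule for the generator then reduces the problem to an ergodic theorem for first moments.

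Section 2 defines the limits and gives the results with some consequences. Section 3 contains the proofs.

## 2. Definition of the limits and statement of main results

Put
$$M(T)=\mathbb E_T\zeta,\qquad p(t)=\mathbb P_\bullet(\zeta>t),\qquad \bar p(t)=a\int_t^\infty p(s)\,ds .$$
Let $W$ be the renewal function of $ap$, that is, the locally bounded solution of $W=1+ap*W$.

**Definition 2.1.** A rule is *subcritical*, *critical* or *supercritical* according as $aM(\bullet)<1$, $=1$ or $>1$. It is *thick* if it is critical and $p(t)\ge ct^{-\kappa}$ for some $c>0$, some $\kappa<2$ and all $t\ge1$.

Under Ford's rule $M(T)=|T|/\alpha$, and $|T(t)|$ is a birth-and-death chain with rates $k-\alpha$ and $k$ in state $k$. Its extinction time has $p(t)=(1+t)^{-1-\alpha}$, so the rule is thick.

Following [12], we describe large trees through the shapes spanned by sampled leaves. Functions on trees are taken to vanish at $\emptyset$. For an internal vertex $v$ write $T_v=A_v\circ B_v$, and define
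$$(f\star g)(T)=\sum_{v}\big(f(A_v)g(B_v)+g(A_v)f(B_v)\big).$$
Given $\mathsf s\in\mathbb T$ and a function $g_j$ for each leaf $j$ of $\mathsf s$, let $\Phi_{\mathsf s}[(g_j)]$ be the $\star$-product of the $g_j$, bracketed according to $\mathsf s$. We write $\Phi_{\mathsf s}[g]$ if all $g_j$ equal $g$. Thus $\Phi_{\mathsf s}[\,|\cdot|\,](T)$ counts the *embeddings* of $\mathsf s$ in $T$, meaning the injections of leaves that preserve the spanned shape.

The *profile* $(x_{\mathsf s})_{\mathsf s\in\mathbb T}$ of a tree with positive leaf weights is obtained by summing the product of the weights over the embeddings of $\mathsf s$. Let $\mathbb X\subset[0,\infty)^{\mathbb T}$ be the set of coordinatewise limits of profiles along which the largest weight tends to $0$. On $\mathbb X$ we have $x_{\mathsf s}\le x_\bullet^{|\mathsf s|}$. Grouping pairs of embeddings by the shape of their union gives
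$$x_{\mathsf s}x_{\mathsf s'}=\sum_{|\mathsf u|=|\mathsf s|+|\mathsf s'|}c_{\mathsf s\mathsf s'}^{\mathsf u}\,x_{\mathsf u}\quad\text{on }\mathbb X,\tag{2.1}$$
with fixed coefficients. In particular $x_\bullet^2=x_{\bullet\circ\bullet}$.

**Definition 2.2.** Let $0<\alpha\le1$. For a leaf $j$ of $\mathsf s$, put $w_j=2(1-\alpha)$ if the sibling of $j$ is a leaf, and $w_j=2\alpha$ otherwise. Let $\mathsf s-j$ be $\mathsf s$ with $j$ removed. A *self-similar Ford$(\alpha)$ diffusion* is a continuous $\mathbb X$-valued process, absorbed at $0$, for which
$$x_\bullet(t)+2\alpha\int_0^t\mathbf 1\{x_\bullet(r)>0\}\,dr\qquad\text{and}\qquad x_{\mathsf s}(t)-\int_0^t\sum_jw_j\,x_{\mathsf s-j}(r)\,dr,\quad|\mathsf s|\ge2,$$
are local martingales.

Its law is determined by its initial state (Lemma 3.7). It is the rooted, Poissonized counterpart of the diffusion in [13]. For $\alpha=\frac12$ it is the self-similar form of the Aldous diffusion, described through sample shapes.

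**Theorem 2.3.** *Consider a thick rule. There are $\alpha\in(0,1)$, called its index, and $m>0$ such that the following hold with $V=2\alpha M$.*

*(a) The functions $W$ and $p$ are regularly varying with indices $\alpha$ and $-1-\alpha$. Moreover, $M(T)\asymp|T|$.*

*(b) Let $T^n$ be copies of the chain, with deterministic initial states such that $n^{-|\mathsf s|}\Phi_{\mathsf s}[V](T^n(0))\to x_{\mathsf s}$ for all $\mathsf s$. Give each leaf the weight $1/(mn)$. Then the profile of $T^n(nt)$ converges in law, locally uniformly in $t\in(0,\infty)$, to the self-similar Ford$(\alpha)$ diffusion started from $x$.*

*(c) Fix $\lambda_0>0$ and times $t_1,\dots,t_l>0$. Mark the leaves of each $T^n(nt_i)$ independently with probability $1-e^{-\lambda_0/(mn)}$. Take the subtrees spanned by the root and the marks, with graph distances divided by $W(n/2)$. These trees with edge lengths converge jointly in law, and the limit depends on the rule only through $\alpha$.*

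Every sequence with $|T^n(0)|=O(n)$ has a subsequence satisfying the hypothesis of (b). Time $0$ is excluded because the number of leaves can change by a constant factor while the twigs equilibrate.

We next identify lengths as diversities. A *forest* is a finite sequence of trees. In the *forest process*, each tree follows the chain independently and is removed at its extinction. While alive, it also inserts a copy of $\bullet$ immediately to its right at rate $a$. The subtrees hanging off the path from a large fringe subtree to the root evolve in this way, for as long as that fringe subtree stays large.

We use the metrics of [7]. A correspondence matches finitely many blocks of two interval partitions in an order-preserving way. Its distortion is the sum of the differences of matched lengths plus the larger of the two unmatched masses, and $d_H'$ is the infimal distortion. For partitions carrying increasing functions that are constant on blocks, $d_{\mathcal J}$ also takes into account the differences of these functions on matched blocks and at infinity. The set $\mathcal I_\alpha$ consists of the partitions $\beta$ for which the diversity
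$$\mathscr D_\beta(u)=\Gamma(1-\alpha)\lim_{h\downarrow0}h^\alpha\,\#\{(b,b')\in\beta:\ b'-b>h,\ b'\le u\}$$
exists for all $u$.

The *type-1 evolution* of [8, Theorem 1.2 and Proposition 2.2] is the diffusion on $\mathcal I_\alpha$ with the following transitions over time $y$. Put $\rho=1/(2y)$. Each block, of length $b$ say, independently vanishes with probability $e^{-b\rho}$. Otherwise it is replaced by a block whose length has Laplace transform
$$\Big(\frac{\rho+\lambda}{\rho}\Big)^{\alpha}\,\frac{e^{b\rho^2/(\rho+\lambda)}-1}{e^{b\rho}-1},\tag{2.2}$$
followed by the jump intervals of an independent subordinator with Laplace exponent $(\rho+\lambda)^\alpha-\rho^\alpha$. The subordinator is run for an independent exponential time of rate $\rho^\alpha$.

**Theorem 2.4.** *Consider forest processes $F^n$ for a thick rule. Suppose that the partitions with block lengths $V(X)/n$, $X\in F^n(0)$, converge in $d_H'$ to $\beta\in\mathcal I_\alpha$. Give the $i$th tree $X$ of $F^n(ny)$ a block of length $|X|/(mn)$ and the function value $i/W(n/2)$. Then the finite-dimensional distributions for $y>0$ converge under $d_{\mathcal J}$ to those of $(\beta^y,\mathscr D_{\beta^y}(\cdot+))$, where $(\beta^y)$ is the type-1 evolution started from $\beta$.*

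The last theorem describes the rules to which these results apply. A rule is *reversible* if some positive measure on $\mathbb T$ is in detailed balance with the jumps between nonempty trees.

**Theorem 2.5.**

*(a) Every continuous path of rules from a subcritical to a supercritical rule contains a critical rule.*

*(b) The thick rules form an open subset of the critical rules, and the index is continuous on this subset.*

*(c) Every reversible critical rule is thick and has index $\frac12$.*

Hence every small local perturbation of Ford's chain is covered, once the single parameter $a$ has been tuned.

**Corollary 2.6.** *Write Ford's rule with parameter $\alpha_0$ as $(q_0,\alpha_0)$, for any $K<K'$, and let $0<\varepsilon<\alpha_0$. For every $q$ close enough to $q_0$ there is $a\in(\alpha_0-\varepsilon,\alpha_0+\varepsilon)$ such that $(q,a)$ is thick, with index within $\varepsilon$ of $\alpha_0$.*

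*Proof.* Under $(q_0,a)$ the drift of $|T|$ is $-\alpha_0+(a-\alpha_0)\#\text{core}$. If $a<\alpha_0$, then $M(\bullet)\le1/\alpha_0$ and the rule is subcritical. If $a>\alpha_0$, the drift is at least $c|T|$ outside a finite set. There $e^{-\lambda|T|}$ is superharmonic for small $\lambda>0$, so $\mathbb P(\zeta=\infty)>0$. Subcriticality and supercriticality are open conditions (Proposition 3.13). Now apply Theorem 2.5(a) and (b) on a short interval of values of $a$. ∎

In particular, every neighbourhood of the Aldous rule contains relatively open sets of critical rules with index different from $\frac12$.

We do not treat chains with a fixed number of leaves, or critical rules that are not thick. Our metric statements concern finitely many times, and we do not prove Gromov–Hausdorff convergence.

## 3. Proofs of Theorems 2.3, 2.4 and 2.5

The parts of the theorems reappear below as propositions and corollaries. We begin with some conventions.

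Constants $c,C>0$ can be chosen uniformly over a neighbourhood of any given rule. Indeed, on such a neighbourhood the rates are bounded, and $\mathbb P_U(T(t)=U')$ is bounded below for fixed $U,U'$ and $t\in[\frac12,1]$. Likewise the number of sojourns of the chain at small trees has a uniform geometric tail. The number of leaves has bounded jumps at rate $O(|T|)$, so Dynkin's formula applies to polynomially bounded functions. We write $\sigma$ for the first time at which the chain is not large.

For a function $g$ on trees, put
$$\|g\|=\sup_T|g(T)|/|T|,\qquad \delta g(A,B)=g(A\circ B)-g(A)-g(B).$$
Call $g$ *local* if $\delta g$ has finite support. For a forest $F$ put $g(F)=\sum_{X\in F}g(X)$.

The *clade* of $T$ is the forest process started from $(T)$. Let $S_tg(T)$ be the mean of $g$ on this clade at time $t$. If $L$ is the generator of the chain, then the positive semigroup $S_t$ has generator
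$$\mathcal Lg=Lg+ag(\bullet).$$
Since $LM=-1$, a critical rule has $\mathcal LM=0$.

Let $G_t$ be the forest process started empty, with further copies of $\bullet$ arriving at its left end at rate $a$. The next lemma is the regenerative property of splitting trees; compare [11, 16].

**Lemma 3.1.** *Suppose $aM(\bullet)\le1$.*

*(a) The forest $G_t$ is obtained by independent draws from a sub-probability measure $\nu_t$, stopping at the first failure. A clade that is nonempty at time $t$ consists of one tree followed by an independent copy of $G_t$.*

*(b) We have $\mathbb P(G_t=\emptyset)=1/W(t)\ge1-a\int_0^tp$, and $\nu_t\le\pi:=a\int_0^\infty\mathbb P_\bullet(T(s)\in\cdot\,)\,ds$.*

*(c) For a critical rule, $\mathbb EM(G_t)=t$ and $\nu_t(M)=t/W(t)$. The forest process started from $F$ survives to time $t$ with probability at most $M(F)/t$.*

*Proof.* (a) Search the genealogy depth first for individuals alive at time $t$. Scan the births of each individual backwards, from time $t$ or from its death. This finds the living individuals in left-to-right order. Whenever one is found, the births not yet scanned are those along its ancestral line. They form a rate $a$ Poisson process on $[0,t]$ carrying independent clades, which is the situation at the start of the search of $G_t$.

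(b) Let $\tilde W(t)-1$ be the mean length of $G_t$, so that $\mathbb P(G_t=\emptyset)=1/\tilde W(t)$. Births occur at mean rate $a\tilde W(s)$. Computing the mean number of entries equal to $T$ in two ways gives
$$\tilde W(t)\nu_t(T)=a\int_0^t\tilde W(s)\,\mathbb P_\bullet(T(t-s)=T)\,ds .$$
Summing over $T$ shows $\tilde W=W$. Both inequalities follow because $W$ is nondecreasing.

(c) The same formula gives $\mathbb EM(G_t)=W(t)\nu_t(M)=W*\bar p\,(t)$. This equals $t$, by integrating the renewal equation. Finally, $M$ is a supermartingale along the forest process, and by (a) its mean given survival is at least $t$. ∎

Suppose that $A\circ B$ is large. The *spine process* is a list $(X_0,X_1,\dots,X_k)$ started from $(A,B)$. It evolves as a forest process, with two changes. First, $X_0$ makes no insertions to its right. Second, whenever $k\ge1$ and $X_0\circ X_1$ is small, these two entries are replaced by $X_0\circ X_1$. We call this a *merger*. By Definition 1.1,
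$$T(t)=(\cdots(X_0\circ X_1)\circ\cdots)\circ X_k$$
is the chain started from $A\circ B$. This representation is modelled on the type-2 evolutions of [9].

A *stage* ends when $X_0$ or $X_1$ dies or the two merge. Stages may have length zero. During a stage, the *tail* $(X_2,\dots,X_k)$ evolves like $G$, independently of $(X_0,X_1)$. At the end of a stage the first entry of the tail, if there is one, becomes the new $X_1$. By induction over stages, Lemma 3.1(a) gives the following intertwining in the sense of [17]:
$$\text{given the history of }(X_0,X_1),\text{ on }\{k\ge1\},\text{ the tail at time }t\text{ has the law of }G_t.\tag{3.1}$$
This holds at fixed times and at the ends of stages.

Let $N(A,B)$ be the expected number of mergers, and put $Z_t=\sum_{i\ge1}M(X_i(t))$. Sums over $r$ below run over the merger times, with multiplicity.

**Lemma 3.2.**

*(a) For polynomially bounded $g$,*
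$$\delta S_tg(A,B)=\mathbb E\sum_{r\le t}\delta S_{t-r}g(X_0,X_1)+\mathbb E\Big[g(T(t))-\sum_{i\ge0}g(X_i(t))\Big],\tag{3.2}$$
*where $(X_0,X_1)$ is the merging pair. The last term is zero if $\delta g$ vanishes on all pairs whose join is large.*

*(b) For a subcritical rule, $N(A,B)\le1/(1-aM(\bullet))$.*

*(c) For a critical rule and $s\ge0$,*
$$\mathbb E\sum_{r>s}\max\{1,r/W(r)\}\le C\,\mathbb EZ_s\le CM(B),\qquad \mathbb E\,\#\{r\le s\}\le CM(B)\,\mathbb P_A(\sigma\le s).$$

*Proof.* (a) Put $D_h=h(T)-\sum_{i\ge0}h(X_i)$. Apart from mergers, its drift is $Lh(T)-\sum_iLh(X_i)-kah(\bullet)=D_{\mathcal Lh}$. At a merger it decreases by $\delta h(X_0,X_1)$. Apply Dynkin's formula with $h=S_{t-r}g$ at time $r$.

(b) By (3.1) and Lemma 3.1(b), each stage is the last one with conditional probability at least $1-aM(\bullet)$.

(c) The process $Z$ has zero drift during a stage, and it loses $M(X_1)$ at the end of the stage. So after any stopping time, the conditional mean of the total future loss is at most the current value of $Z$. Each merger causes a loss of at least $c$.

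After a merger at time $r$, the next stage starts with $X_0$ small and $X_1$ drawn from $\nu_r$. Condition on the path that $X_0$ would follow on its own. With probability at least $c$ this path dies within unit time, and then the stage lasts at most one unit. As $M(X_1)$ has drift $-1$, optional stopping shows that the mean loss at the end of this stage is at least $c(\nu_r(M)-1)=c(r/W(r)-1)$. Adding the two losses proves the first bound.

No merger occurs before the time $\sigma$ of the chain started from $A$. Until then, $(X_1,\dots,X_k)$ is the clade of $B$ and is independent of that chain. So $Z$ has conditional mean at most $M(B)$ at time $\sigma$, which gives the second bound. ∎

Let $I_U(T)$ be the number of fringe subtrees of $T$ equal to $U$. This is a local function.

**Lemma 3.3.** *Fix any rule, $R>0$, a local function $g$ and a large tree $U$.*

*(a) $\mathbb P_A(\sigma\le R)\le Ce^{-c|A|}$.*

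*(b) For $t\le R$, a move of either kind in Definition 1.1 changes $S_tg$ by at most $C$.*

*(c) For large $A$, we have $\mathbb E_AI_U(T(1))\ge c|A|$ and $\operatorname{Var}_AI_U(T(1))\le C|A|$.*

*Proof.* (a) For $C_1$ large, $\exp(-e^{C_1(t-R)}|T(t)|)$ is a supermartingale on $[0,R]$.

(b) Increase $K$ so that the last term of (3.2) vanishes. The number of mergers by time $R$ is dominated by a rate $a$ Yule population, and it is zero unless $\sigma\le R$. By (a), Cauchy–Schwarz and symmetry, $|\delta S_tg(A,B)|\le Ce^{-c|A\circ B|}$. Now write
$$S_tg(T)=|T|\,S_tg(\bullet)+\sum_v\delta S_tg(A_v,B_v).$$
A move affects boundedly many vertices and their ancestors. These ancestors have distinct fringe sizes, so the total change is bounded.

(c) The tree $A$ has at least $|A|/(2K)$ core vertices. Fix one of them, $v$, and choose a minimal large fringe subtree in each large child of $v$. With probability at least $c$, nothing moves during $[0,1]$ in these subtrees or in the small children of $v$. Then $v$ stays in the core. Independently, with probability at least $c$, a leaf is inserted at $v$ before time $\frac12$ and has become $U$ at time $1$. Different $v$ give different copies of $U$, which proves the bound on the mean.

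The process $S_{1-t}I_U(T(t))$ has bounded drift. By (b) it has bounded jumps, at rate $O(|T(t)|)$. This gives the variance bound. ∎

**Lemma 3.4 (product rule).** *For any functions $f$ and $g$,*
$$\mathcal L(f\star g)=\mathcal Lf\star g+f\star\mathcal Lg+af(\bullet)g+ag(\bullet)f+e(f,g),$$
*where $e(f,g)(T)$ is the sum of $e(f,g)(U)$ over the twigs $U$ of $T$. Each $e(f,g)(U)$ is bilinear in the values of $f$ and $g$ on trees with at most $K'$ leaves, with coefficients continuous in the rule.*

*Proof.* If $A\circ B$ is large, Definition 1.1 gives
$$\delta\mathcal Lh(A,B)=(L_A+L_B)\,\delta h(A,B)+a\,\delta h(A\circ B,\bullet),$$
where $L_A$ and $L_B$ act on the two arguments. Take $h=f\star g$, so that $\delta h(A,B)=f(A)g(B)+g(A)f(B)$. Substitute $Lf=\mathcal Lf-af(\bullet)$, and likewise for $g$. The right side becomes
$$\delta\big(\mathcal Lf\star g+f\star\mathcal Lg+af(\bullet)g+ag(\bullet)f\big)(A,B).$$
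So the remainder $e(f,g)$ is additive at every core vertex. On small trees it has the stated form by definition. ∎

In place of thickness we now use a weaker condition, which may also be restricted to a finite horizon. For $\theta\in(0,1)$ and $\tau\le\infty$, it reads
$$\text{the rule is critical, and }\ p(t)\ge\theta t^{-1/\theta},\quad t\bar p(t)\ge\theta t^\theta\ \text{ for }1\le t\le\tau.\tag{H}$$
Constants may depend on $\theta$, but not on $\tau$.

**Proposition 3.5 (almost additivity).** *For every critical rule, $M$ is polynomially bounded and $S_tM=M$. Under (H), with $\gamma=\theta^2/16$,*
$$M(T)\asymp|T|,\qquad N(A,B)+|\delta M(A,B)|\le C|B||A|^{-\gamma},$$
*whenever $|T|\le\tau^4$, $|B|\le|A|$ and $K<|A\circ B|\le\tau^4$.*

*Proof.* The process $\sum_{i\ge0}M(X_i)$ has drift $-1$ until extinction, and it changes by a bounded amount at each merger. Localization and Lemma 3.2(c) give $M(A\circ B)\le M(A)+CM(B)$. A leaf lies in the smaller child of at most $\log_2|T|$ of its ancestors. Hence $M$ is polynomially bounded, and so $S_tM=M$.

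A fringe subtree $X$ of $T$ follows the chain while it is large, so $M(X)\le\mathbb E_X\sigma+C\le M(T)+C$. By (3.1) and $\mathbb E\zeta<\infty$,
$$\mathbb E\sum_{i\ge0}M(X_i(t))\le2\,\mathbb E(\zeta-t)_++(2C+t)\,\mathbb P(\zeta>t)\longrightarrow0 .$$
Letting $t\to\infty$ in (3.2) with $g=M$ therefore gives $|\delta M(A,B)|\le CN(A,B)$.

Now assume (H) and put $s=(|A|\wedge\tau)^{\theta/4}$. We claim that $N(A,B)\le CM(B)s^{-\theta}$, and for this we may suppose that $s$ is large. Renewal functions are subadditive, so for $r\ge s$,
$$r/W(r)\ge s/(2W(s))\ge s\bar p(s)/2\ge cs^\theta .$$
By Lemma 3.2(c), it remains to bound $\mathbb P_A(\sigma\le s)$.

Splitting $\zeta$ into sojourns at small trees and excursions through large ones gives
$$p(2s^2)\le Cse^{-cs}+s\max_{K<|U|\le K'}\mathbb P_U(\sigma>s).$$
So one of these trees $U$ has $\mathbb P_U(\sigma>s)\ge cs^{-3/\theta}\ge c|A|^{-3/4}$. By Lemma 3.3, with probability at least $1-C/|A|$ the chain started from $A$ is large throughout $[0,1]$ and then contains $c|A|$ copies of $U$. These copies evolve independently while they are large. Thus $\mathbb P_A(\sigma\le s)\le C/|A|$, which proves the claim.

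In the stated range we now have $N(A,B)\le CM(B)|A|^{-\gamma}$, and therefore
$$M(A\circ B)=M(A)+M(B)\big(1+O(|A|^{-\gamma})\big).$$
Iterate this down to the maximal fringe subtrees with at most $l$ leaves, for a large constant $l$. Along the ancestors at which a given subtree lies in the smaller child, fringe sizes at least double. So the products of the error factors are bounded above and below. This gives $M(T)\asymp|T|$ and completes the proof. ∎

Let $g^{(l)}(T)$ be the sum of $g$ over the maximal fringe subtrees of $T$ with at most $l$ leaves. It is a local function. The same doubling argument shows that
$$|\delta g(A,B)|\le C|B||A|^{-\gamma}\ \text{ for all }|B|\le|A|\quad\Longrightarrow\quad|g(T)-g^{(l)}(T)|\le C'l^{-\gamma}|T|.\tag{3.3}$$
Let $\mathcal G$ be the $\|\cdot\|$-closure of the local functions.

**From here through Proposition 3.12, we fix a rule satisfying (H) with $\tau=\infty$.** Every thick rule qualifies. By (3.3), $M\in\mathcal G$.

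**Proposition 3.6 (ergodic theorem).** *For each $g\in\mathcal G$ there is a number $\langle g\rangle$ such that $\|S_tg-\langle g\rangle M\|\to0$ as $t\to\infty$.*

*Proof.* The semigroup is a contraction for the equivalent norm $\sup|g|/M$. So we may take $g$ local, and increase $K$ so that the last term of (3.2) vanishes. Then $|\delta S_tg(A,B)|\le C|B||A|^{-\gamma}$ for $|B|\le|A|$, uniformly in $t$. By (3.3), the orbit of $g$ is relatively compact.

For each $T$, the map $t\mapsto S_tg(T)$ has bounded derivative. Hence there are $t_i\to\infty$ such that $S_{t_i+t}g\to g_t$ in norm for every $t\in\mathbb R$, with $|g_t|\le CM$. Decomposing a clade at the births of its ancestor gives
$$g_t(T)=\mathbb E_T\,g_{t-s}(T(s))+a\int_0^s\mathbb P_T(\zeta>r)\,g_{t-r}(\bullet)\,dr .$$
The first term is $O(\mathbb E_T(\zeta-s)_+)$ and vanishes as $s\to\infty$.

Taking $T=\bullet$, the bounded continuous function $t\mapsto g_t(\bullet)$ is invariant under convolution with the probability density $ap$. By the Choquet–Deny theorem [4], such a function is constant. The display now shows that $g_0$ is a multiple of $M$. Since $M$ is fixed and $S_t$ is a contraction, the whole orbit converges to $g_0$. ∎

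By Lemma 3.4, $\mathcal L(M\star M)=2M+e(M,M)$ belongs to $\mathcal G$. Also $\langle\mathcal L(M\star M)\rangle\ge0$, because $\int_0^tS_r\mathcal L(M\star M)(\bullet)\,dr=S_t(M\star M)(\bullet)\ge0$. We define
$$\alpha=\frac2{2+\langle\mathcal L(M\star M)\rangle}\in(0,1],\qquad V=2\alpha M,\qquad m=\frac{\langle|\cdot|\rangle}{2\alpha}>0 .$$
With these definitions,
$$aV(\bullet)=2\alpha,\qquad\langle\mathcal L(V\star V)-4(1-\alpha)V\rangle=0,\qquad\langle|\cdot|/m-V\rangle=0.\tag{3.4}$$

**Lemma 3.7.** *The law of a self-similar Ford$(\alpha)$ diffusion is determined by its initial state. Its mass $x_\bullet$ is a squared Bessel process $\mathrm{BESQ}(-2\alpha)$, absorbed at $0$.*

*Proof.* Since $x_\bullet^2=x_{\bullet\circ\bullet}$, the quadratic variation of $x_\bullet$ is $4\int x_\bullet\,dt$. This identifies the conditional law of the future of $x_\bullet$, given the past of the whole process. As $x_{\mathsf s}\le x_\bullet^{|\mathsf s|}$, all the local martingales in Definition 2.2 are martingales.

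By induction on $|\mathsf s|$, the conditional mean of $x_{\mathsf s}(t)$ given the past at time $s$ is a determined function of $x(s)$. By (2.1), the same is true of all conditional moments. The mass has an exponential moment and the ratios $x_{\mathsf s}/x_\bullet^{|\mathsf s|}$ are bounded, so these moments determine the conditional law of $x(t)$. ∎

In the convergence theorem we let the rule vary, as this is needed for Theorem 2.5(b).

**Proposition 3.8.** *Let $n\to\infty$ along a sequence. Take rules converging to the fixed rule, the $n$th satisfying (H) with a common $\theta$ and $\tau=\sqrt n$. Let $T^n$ follow the $n$th rule, with $|T^n(0)|=O(n)$. Put $V_n=2\alpha M_n$ and*
$$x^n_{\mathsf s}(t)=n^{-|\mathsf s|}\Phi_{\mathsf s}[V_n](T^n(nt)).$$
*If $x^n(0)\to x$, then $x^n$ converges in law, locally uniformly, to the self-similar Ford$(\alpha)$ diffusion started from $x$. Replacing $V_n$ by $|\cdot|/m$ changes each coordinate by $o(1)$ in probability, locally uniformly on $(0,\infty)$. In particular, Theorem 2.3(b) holds.*

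*Proof. Step 1: a priori bounds.* The extinction times from any fixed tree converge in law. From $\bullet$ their means $1/a_n$ also converge, so they are uniformly integrable. By irreducibility they are then uniformly integrable from every tree, and $M_n\to M$ pointwise. Proposition 3.5 and (3.3) improve this to
$$\sup_{|T|\le n^2}|V_n(T)-V(T)|/|T|\to0.\tag{3.5}$$
As $M_n$ is a supermartingale, the size ever exceeds $\Lambda n$ with probability at most $C/\Lambda$. We stop the chain when this happens, and let $\Lambda\to\infty$ at the end.

Write $d=|\mathsf s|$. Counting embeddings gives
$$|\Phi_{\mathsf s}[(g_j)](T)|\le|T|^d\prod_j\|g_j\|.\tag{3.6}$$
If each move changes each $g_j$ by $O(1)$, then it changes $\Phi_{\mathsf s}[(g_j)]$ by $O(|T|^{d-1})$. This follows by induction on $\mathsf s$, since the subtrees branching off the ancestral line of a move are disjoint.

*Step 2: local equilibrium.* Suppose that all $g_j\in\mathcal G$ and that $\langle g_j\rangle=0$ for some $j$. We claim that, for $0<t_0<t_1$,
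$$\sup_{t_0\le t\le t_1}n^{-d}\,|\Phi_{\mathsf s}[(g_j)](T^n(nt))|\to0\quad\text{in probability}.\tag{3.7}$$
Replace the $g_j$ by local functions within distance $\varepsilon$. By Proposition 3.6, choose $R$ with $\prod_j\|S_Rg_j\|\le C\varepsilon$, where $S$ belongs to the fixed rule. Consider
$$Y_r=\Phi_{\mathsf s}[(S_{R-r}g_j)](T^n(t+r)),\qquad0\le r\le R .$$
By (3.6), $|Y_0|\le C\varepsilon n^d$. By Lemma 3.3(b), the jumps of $Y$ are $O(n^{d-1})$, and they occur at rate $O(n)$. By Lemma 3.4, its drift under the fixed rule would be $O(n^{d-1})$. So its actual drift is $o(n^d)$.

Burkholder's inequality bounds the fourth moment of the martingale part by $Cn^{4d-2}$. Hence $|Y_R|\le C\varepsilon n^d$ except with probability $O(n^{-2})$. Take a union bound over a grid of $O(n^{3/2})$ values of $t$ with mesh $n^{-1/2}$. With probability tending to one, each mesh interval contains $O(\sqrt n)$ moves, and these change $\Phi_{\mathsf s}$ by $O(n^{d-1/2})$. This proves (3.7). The last assertion about $|\cdot|/m$ follows from (3.4), (3.5) and multilinearity.

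*Step 3: drifts.* Let $d\ge2$, and apply Lemma 3.4 for the $n$th rule repeatedly to $\Phi_{\mathsf s}[V_n]$. Here $\mathcal L_nV_n=0$, and $L_n$ and $\mathcal L_n$ agree on $\Phi_{\mathsf s}[V_n]$. There are three kinds of terms.

- A leaf $j$ whose sibling is not a leaf contributes $2\alpha\,\Phi_{\mathsf s-j}[V_n]$.
- A pair of sibling leaves $j,j'$ contributes $\Phi_{\mathsf s-j}$, with the function $\mathcal L_n(V_n\star V_n)=4\alpha V_n+e_n(V_n,V_n)$ at $j'$ and $V_n$ at the other leaves.
- The remainders $e_n$ from the other vertices of $\mathsf s$ contribute $O(n^{d-2})$.

By (3.5), the function at $j'$ converges to $\mathcal L(V\star V)$ in the sense of (3.5). By (3.4) and (3.7), we may replace it by $4(1-\alpha)V_n$. So the drift of $x^n_{\mathsf s}$ is bounded. On $[t_0,t_1]$ it equals $\sum_jw_jx^n_{\mathsf s-j}+o(1)$, uniformly in probability. The drift of $x^n_\bullet$ is exactly $-2\alpha$ until extinction.

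*Step 4: tightness and identification.* By (3.3), (3.5) and (3.6), replacing $V_n$ by $V^{(l)}$ changes $x^n_{\mathsf s}$ by $O(l^{-\gamma})+o(1)$. Spread the value of $V$ on each maximal subtree of size at most $l$ evenly over its leaves. The resulting profile differs from $\Phi_{\mathsf s}[V^{(l)}]$ by $O(n^{d-1})$, since only embeddings with two leaves in one such subtree are affected.

Consequently the jumps of $x^n$ vanish, its limit points take values in $\mathbb X$, and it satisfies (2.1) up to a uniform $o(1)$. Thus $x^n_{\mathsf s}$ has bounded drift, and its square is uniformly close to a process with bounded drift. For bounded stopping times $\xi$ it follows that
$$\mathbb E\big(x^n_{\mathsf s}(\xi+h)-x^n_{\mathsf s}(\xi)\big)^2\le Ch+o(1).$$
Aldous's criterion [1] gives tightness, with continuous limits. In any limit, $x_\bullet$ is a nonnegative supermartingale and so is absorbed at $0$. By Step 3 the limit satisfies Definition 2.2, and Lemma 3.7 identifies it. ∎

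**Corollary 3.9.** *Let $F^n$ be forest processes with $V(F^n(0))/n\to b$. Then $V(F^n(nt))/n$ converges to $\mathrm{BESQ}(0)$ started from $b$, and $\mathbb P(F^n(ny)=\emptyset)\to e^{-b/(2y)}$. Also $V(G_{nt})/n$ converges to $\mathrm{BESQ}(2\alpha)$ started from $0$. At positive times, replacing $V$ by $|\cdot|/m$ changes these quantities by $o(1)$ in probability. Finally, Theorem 2.3(a) holds, and the rule is thick.*

*Proof.* Let $\iota=1$ if there are arrivals at the left end, and $\iota=0$ otherwise. Put
$$Q(F)=\sum_i(V\star V)(X_i)+\sum_{i\ne j}V(X_i)V(X_j).$$
By Step 4, $Q(F)=V(F)^2+o(n^2)$ on forests of size $O(n)$. The drift of $V(F)$ is $2\alpha\iota$. The drift of $Q(F)$ is
$$\sum_i\mathcal L(V\star V)(X_i)+4\alpha(1+\iota)V(F).$$
Step 2 with $d=1$ applies unchanged to $g(F)$, whose drift is $\mathcal Lg(F)+O(1)$. So we may replace the drift of $Q$ by $(4+4\alpha\iota)V(F)$. The argument of Step 4 now gives the limit $\mathrm{BESQ}(2\alpha\iota)$.

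The upper bound on the limiting extinction probability follows from the portmanteau theorem. For the lower bound, Lemma 3.1(c) gives
$$\mathbb P(F^n(ny)=\emptyset)\ge\mathbb P\big(V(F^n(n(y-\varepsilon)))<\eta n\big)-C\eta/\varepsilon .$$
Let $n\to\infty$, then $\eta\to0$, then $\varepsilon\to0$.

Let $0<s<t$. The forest $G_{nt}$ is empty exactly when neither $G_{n(t-s)}$ nor the later arrivals leave descendants. These two events are independent. The limit $\Xi$ of $V(G_{n(t-s)})/n$ is gamma distributed with shape $\alpha$ and scale $2(t-s)$. Hence
$$W(ns)/W(nt)\to\mathbb E\,e^{-\Xi/(2s)}=(s/t)^\alpha .$$
So $W$ is regularly varying with index $\alpha$. Since $W(t)\le1/\bar p(t)\le t^{1-\theta}/\theta$, we have $\alpha<1$.

The Laplace–Stieltjes transform of $W$ is $\big(\lambda\int_0^\infty e^{-\lambda t}\bar p(t)\,dt\big)^{-1}$. Karamata's Tauberian theorem and the monotone density theorem [3, §1.7] show that $\bar p$ and $p$ are regularly varying, with indices $-\alpha$ and $-1-\alpha$. ∎

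**Proposition 3.10.** *Theorem 2.4 holds.*

*Proof.* Fix $y>0$ and put $\rho=1/(2y)$. For $\lambda_1,\lambda_2\ge0$, put $\lambda=\lambda_1+\lambda_2$ and $h=(\lambda_1|\cdot|/m+\lambda_2V)/n$. By Lemma 3.1 and Corollary 3.9,
$$\frac1{1+W(ny)\,\nu_{ny}(1-e^{-h})}=\mathbb E\,e^{-h(G_{ny})}\to(1+\lambda/\rho)^{-\alpha}.$$
Since $W(n/2)/W(ny)\to\rho^\alpha$, this says that
$$W(n/2)\,\nu_{ny}(1-e^{-h})\to(\rho+\lambda)^\alpha-\rho^\alpha.\tag{3.8}$$

Index the entries of $G_{ny}$ in units of $W(n/2)$. Their number converges to an exponential variable of rate $\rho^\alpha$. By (3.8), the partial sums of their masses converge in the Skorokhod topology to an independent subordinator with the stated exponent. The limit is the same for both notions of mass.

This subordinator has no drift, so matching the largest jumps gives convergence in $d_{\mathcal J}$. The function value on a limiting block is the time of the corresponding jump. The Lévy tail is asymptotic to $u^{-\alpha}/\Gamma(1-\alpha)$ as $u\downarrow0$, so by the strong law this time equals the diversity.

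Next consider the clade of a tree $X$ with $V(X)/n\to b>0$. It survives with probability tending to $1-e^{-b\rho}$. The Laplace transform of its total mass tends to $e^{-b\rho\lambda/(\rho+\lambda)}$. Condition on survival and divide by the transform of the independent copy of $G_{ny}$. This gives (2.2) for the leftmost tree, again jointly for both masses.

By convergence in $d'_H$, the initial forest consists of a fixed finite number of such trees and a remainder of $V$-mass at most $\varepsilon n$. The remainder survives with probability at most $C\varepsilon/y$. Concatenation proves convergence at time $y$. The $V$-partitions converge jointly to the same limit, so the Markov property extends the result to finitely many times. ∎

For Theorem 2.3(c) we must show that little length lies close to the leaves.

**Lemma 3.11.** *If $|T^n(0)|=O(n)$ and $t>0$, then for $0<\eta<1$,*
$$\limsup_{n\to\infty}\frac1{nW(n)}\,\mathbb E\sum_v\big(|T^n(nt)_v|\wedge\eta n\big)\le C\eta^\alpha .$$

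*Proof.* In the spine process put $P_s=\mathbb E\sum_{i\ne j}M(X_i(s))M(X_j(s))$, with indices starting at $0$. The sum has zero drift apart from mergers. By (3.1), a merger at time $r$ increases it by at most $Cr$ in conditional mean.

Lemma 3.1 gives $\mathbb E\sum_{i\ne j}M(Y_i)M(Y_j)=2s^2$ for the entries $Y_i$ of $G_s$. Hence (3.1) also yields
$$P_s\ge2s\,\mathbb E\Big[\sum_{i\ge0}M(X_i(s));\,k\ge1\Big]\ge2s^2\,\mathbb P(k\ge1\text{ at time }s).\tag{3.9}$$
By Lemma 3.2(c), for $1\le s\le s'\le2s$,
$$P_{s'}\le P_s+Cs^{1-\theta}\,\mathbb EZ_s\le(1+Cs^{-\theta})P_s .$$
Also $P_s\le CM(A)M(B)$ for $s\le1$. Thus $P_s\le C|A||B|$ for all $s$.

Let $\ell$ be the length of $G_s$. Then $\mathbb E(1+\ell)=W(s)$ and $\mathbb E[(1+\ell)M(G_s)]=2sW(s)$. Together with (3.1) and (3.9), this gives
$$\mathbb E\big[k(s)\,(|T(s)|\wedge\eta n)\big]\le C|A||B|\,W(s)\,s^{-2}(s\wedge\eta n),\qquad s\ge1.\tag{3.10}$$

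Regard a vertex created by an insertion at $v$ as an offspring of $v$. Each core vertex then descends from an initial core vertex, or from one created by a twig move. The descendants of such a founder that have remained in the core are the $k$ spinal vertices of its spine process.

The initial founders satisfy $\sum_v|A_v||B_v|=O(n^2)$. Later founders have bounded size at their creation, and they are created at mean rate $O(n)$. Vertices outside the core contribute $O(n)$. By (3.10), the expectation in the lemma is at most
$$C\eta nW(n)+Cn+Cn\int_1^{nt}W(s)s^{-2}(s\wedge\eta n)\,ds .$$
Since $0<\alpha<1$, Karamata's theorem bounds the integral by $CW(\eta n)$. ∎

**Proposition 3.12.** *Theorem 2.3(c) holds.*

*Proof.* Fix $t>0$ and write $T=T^n(nt)$. Add independent auxiliary marks, with $\lambda$ in place of $\lambda_0$. Let $H(v)$ be the height of $v$ divided by $W(n/2)$. Let $J_\lambda(v)$ count the subtrees that branch off the path from the root to $v$ and contain an auxiliary mark. We claim that for each $\eta>0$,
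$$\max_{|T_v|>\eta n}|H(v)-\lambda^{-\alpha}J_\lambda(v)|\to0\quad\text{in probability, as }n\to\infty\text{ and then }\lambda\to\infty.\tag{3.11}$$

We may suppose that the tree at time $n(t-\varepsilon)$ has at most $\Lambda n$ leaves. Call its minimal fringe subtrees with more than $\eta'n$ leaves *tops*. There are at most $\Lambda/\eta'$ of them. By Proposition 3.8, if $\varepsilon$ is small given $\eta'$, they all stay large until time $nt$ with probability close to one.

Cut the tree into the tops and the subtrees hanging off the union of the paths from the root to the tops. If there are no tops, the whole tree is one piece. Each piece has at most $2\eta'n$ leaves. While the tops stay large, every vertex off the evolving paths lies in a tree of the forest process started from the pieces. In this coupling, insertions at the vertices where the paths fork are attributed to distinct tops.

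Since $|\cdot|^2\le C(M\star M+M)$ and $\mathcal L(M\star M)\le CM$, the sum of squared sizes in this forest has mean at most $C_\Lambda(\eta'+\varepsilon)n^2$ after time $\varepsilon n$. Take $\eta'$ and then $\varepsilon$ small. With probability close to one, every $v$ with $|T_v|>\eta n$ lies on one of the paths.

The subtrees along each path follow a forest process. By Lemma 3.1, at time $nt$ they form a tight number of groups, each consisting of one tree and a copy of $G_{\varepsilon n}$. Put $\rho=1/(2\varepsilon)$. By (3.8), the entries of such a copy that contain auxiliary marks converge to a Poisson process of rate $(\rho+\lambda)^\alpha-\rho^\alpha$ per unit of rescaled length. This rate is asymptotic to $\lambda^\alpha$, so the law of large numbers proves (3.11).

Now let $u$ be a leaf or branch point of the subtree spanned by the original marks. Let $u^*$ be the last vertex on the path from the root to $u$ whose fringe subtree carries at least $2\eta\lambda/m$ auxiliary marks, or the root if there is none. For large $\lambda$, with probability close to one, either $u^*$ is the root or $|T_{u^*}|>\eta n$, and all later vertices of the path have fringe size at most $3\eta n$.

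On this event, Lemma 3.11 bounds $H(u)-H(u^*)$ by a variable whose mean is asymptotically $O(\eta^\alpha)$. By (3.11), $H(u)$ is therefore approximated in probability by $\lambda^{-\alpha}J_\lambda(u^*)$.

This last quantity is determined by the shape spanned by the two kinds of marks. Given a tree with profile $x$, marks of total intensity $\lambda'$ span the shape $\mathsf s$ with probability
$$e^{-\lambda'x_\bullet}(\lambda')^{|\mathsf s|}\,x_{\mathsf s}/|\mathrm{Aut}\,\mathsf s|+o(1).$$
So by Proposition 3.8 the approximations converge in law, jointly with the shapes and jointly over $t_1,\dots,t_l$. Their limits depend on the rule only through $\alpha$. The laws in Theorem 2.3(c) are therefore Cauchy in the Prokhorov metric, and their limit has the same property. ∎

We now release the fixed rule and turn to Theorem 2.5.

**Proposition 3.13.** *The subcritical rules and the supercritical rules form open sets. Hence Theorem 2.5(a) holds.*

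*Proof.* Each $p(t)$ is continuous in the rule, so supercriticality is open by Fatou's lemma.

Take a subcritical rule. The clade of $\bullet$ has finite mean total progeny, and $\int_0^\infty S_t1(\bullet)\,dt<\infty$. Put $u_t=S_t|\cdot|$. By positivity, $\|u_t\|$ is submultiplicative. We show that $\omega=\lim t^{-1}\log\|u_t\|$ is negative.

Suppose instead that $\omega\ge0$. For $\omega<\lambda\le\omega+1$, put $g_\lambda=\int_0^\infty e^{-\lambda t}u_t\,dt$, so that $\mathcal Lg_\lambda=\lambda g_\lambda-|\cdot|$. We claim that
$$g_\lambda(T)\asymp g_\lambda(\bullet)\,|T|\quad\text{uniformly in }\lambda\text{ and }T.\tag{3.12}$$
For small $T$ this follows from irreducibility. The Laplace transform of (3.2) and Lemma 3.2(b) then give $|\delta g_\lambda|\le Cg_\lambda(\bullet)$, which proves the upper bound.

For the lower bound, put
$$v_\lambda=\max_{K<|U|\le K'}\mathbb E_U\int_0^\sigma e^{-\lambda t}|T(t)|\,dt\ \ge\ c .$$
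Split the lives of the members of a clade into small sojourns and large excursions. This gives $g_\lambda(\bullet)\le Cv_\lambda$. On the other hand, Lemma 3.3(c) gives $g_\lambda(T)\ge c|T|v_\lambda$ for large $T$. This proves (3.12).

If $g_\lambda(\bullet)$ stayed bounded as $\lambda\downarrow\omega$, we would have $\mathcal Lg_\lambda\le(\lambda-c)g_\lambda$. Then $\omega\le\lambda-c$ for all $\lambda$ close to $\omega$, which is impossible. So $g_\lambda(\bullet)\to\infty$. A subsequence of $g_\lambda/g_\lambda(\bullet)$ then converges pointwise to some $g\asymp|\cdot|$ with $\mathcal Lg=\omega g$. In particular $u_t(\bullet)\asymp e^{\omega t}$.

Lemma 3.4 gives $\mathcal L(g\star g)\le2\omega\,g\star g+Cg$, and so $S_t|\cdot|^2(\bullet)\le C(1+t)e^{2\omega t}$. By Cauchy–Schwarz, $S_t1(\bullet)\ge c/(1+t)$. This contradicts integrability, so $\omega<0$.

Choose $t$ with $\|u_t\|\le\frac12$, and put $f=\int_0^tu_s\,ds$. Then $f\asymp|\cdot|$ and $Lf\le\mathcal Lf\le-|\cdot|/2$. By Lemma 3.3(b), each move changes $f$ by $O(1)$. So every nearby rule has $Lf\le-|\cdot|/4\le-cf$. The extinction times of these rules have uniformly exponential tails. Hence $M(\bullet)$ is continuous at the given rule, and subcriticality is open. ∎

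**Proposition 3.14.** *Theorem 2.5(b) holds.*

*Proof.* Let critical rules, indexed by $j$, converge to a thick rule of index $\alpha$. Fix $\alpha<\alpha'<\alpha''<1$. By Theorem 2.3(a), there is $c_0>0$ with $p(t)\ge2c_0t^{-1-\alpha''}$ for all $t\ge1$. Put
$$\tau_j=\inf\{t\ge1:\ p_j(t)\le c_0t^{-1-\alpha''}\}.$$
Then $\tau_j\to\infty$, and the $j$th rule satisfies (H) with a common $\theta$ and $\tau=\tau_j/2$.

A $\mathrm{BESQ}(-2\alpha)$ process doubles its initial value with probability $2^{-1-\alpha}$. So for each $\varepsilon>0$ there is $n_0$ with the following property. If $j\ge n_0$ and $n_0\le|T|\le\tau_j^2/4$, then under the $j$th rule
$$\Big|\mathbb P_T\big(\sup_tM_j(T(t))\ge2M_j(T)\big)-2^{-1-\alpha}\Big|\le\varepsilon,\qquad\mathbb P_T(\zeta>M_j(T))\ge c.\tag{3.13}$$
Indeed, a sequence of counterexamples would have a subsequence contradicting Proposition 3.8 with $n=|T|$. Doublings at late times are negligible there, because $M_j$ is a supermartingale.

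Choose $\varepsilon$ with $2^{-1-\alpha}-\varepsilon\ge2^{-1-\alpha'}$, and let $1\le t\le\tau_j$. From $\bullet$, the chain reaches a fixed, sufficiently large tree with probability at least $c$. At most $\log_2t+1$ successive doublings then bring $M_j$ above $t$. By Proposition 3.5 the sizes involved are $O(t)$, so they lie in the range of (3.13) when $j$ is large. From there the chain survives for a further time $t$ with probability at least $c$. Thus
$$p_j(t)\ge c_1t^{-1-\alpha'}\qquad\text{for }1\le t\le\tau_j,$$
with $c_1$ independent of $j$. For large $j$ this is incompatible with $\tau_j<\infty$. So the $j$th rule is thick.

Finally, let $\alpha_j$ be its index. Letting $|T|\to\infty$ in (3.13) gives $|2^{-1-\alpha_j}-2^{-1-\alpha}|\le\varepsilon$ for large $j$. Hence $\alpha_j\to\alpha$. ∎

**Proposition 3.15.** *Theorem 2.5(c) holds.*

*Proof.* Let $\mu$ be a reversible measure, and let $B$ be large. For distinct trees $A$ and $A'$, the jump rate from $A\circ B$ to $A'\circ B$ is $1+\mathbf 1\{A=B\}$ times the rate from $A$ to $A'$. By detailed balance and irreducibility, $(1+\mathbf 1\{A=B\})\,\mu(A\circ B)/\mu(A)$ does not depend on $A$. By symmetry we may scale $\mu$ so that
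$$\mu(A\circ B)=\frac{\mu(A)\mu(B)}{1+\mathbf 1\{A=B\}}\qquad\text{whenever }B\text{ is large}.\tag{3.14}$$

Take $A$ small, and take $B$ with two large children. Detailed balance between $A\circ B$ and $B$ reads $\mu(A)q(A,\emptyset)=a\mathbf 1\{A=\bullet\}$. So, with $\mu(\emptyset)=1$, the measure $\mu$ is reversible for the chain that jumps from $\emptyset$ to $\bullet$ at rate $a$. That chain is positive recurrent. Hence $\mu$ is the measure $\pi$ of Lemma 3.1(b), whose total mass on $\mathbb T$ is $aM(\bullet)=1$.

Let $\Pi(z)=\sum_T\pi(T)z^{|T|}$. Let $\Pi_0$ be the contribution of the small trees, and $\Pi_1$ that of the large trees with two small children. Both are polynomials with nonnegative coefficients. By (3.14),
$$\Pi-\Pi_0=\tfrac12(\Pi-\Pi_0)^2+\Pi_0(\Pi-\Pi_0)+\Pi_1,\qquad\text{so}\qquad(1-\Pi)^2=(1-\Pi_0)^2-2\Pi_1 .$$
The right side vanishes at $z=1$. Its derivative there is strictly negative, since $\Pi_0(1)<1$. Therefore
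$$1-\Pi(z)\sim C\sqrt{1-z}\qquad\text{as }z\uparrow1.\tag{3.15}$$

Put $f=1-e^{-|\cdot|/t}$ for $t\ge1$. By (3.15), $\pi(f)\asymp\pi(f^2)\asymp t^{-1/2}$. The Dirichlet form of the chain killed at $\zeta$ satisfies
$$-\pi(fLf)\le Ct^{-2}\,\pi\big(|\cdot|\,e^{-|\cdot|/t}\big)\le Ct^{-1}\pi(f)\le Ct^{-3/2}.$$
Since $0\le f\le1$, the spectral theorem and Jensen's inequality give
$$\bar p(t)=\mathbb P_\pi(\zeta>t)\ge\pi(f\,e^{tL}f)\ge\pi(f^2)\exp\big(t\,\pi(fLf)/\pi(f^2)\big)\ge ct^{-1/2}.\tag{3.16}$$

On the other hand, $M(T)\le C|T|^b$ for some $b$, by Proposition 3.5. So (3.15) and Markov's inequality give $\bar p(t)\le Cl^{-1/2}+Cl^b/t$ for every $l\ge1$. Thus $\bar p$ decays at least polynomially. With (3.16), there is $D$ such that $\bar p(t^D)\le\bar p(t)/2$ for large $t$, and hence $p(t)\ge ct^{-D-1/2}$. So (H) holds with $\tau=\infty$, and the rule is thick by Corollary 3.9.

It remains to find the index. By (3.16), $W(t)\le1/\bar p(t)\le C\sqrt t$. By (3.8) and $\nu_t\le\pi$, we have $c\le W(t)\nu_t(f)\le W(t)\pi(f)$ for large $t$, so $W(t)\ge c\sqrt t$. Hence $\alpha=\frac12$. ∎
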